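\documentclass[11pt]{amsart}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsthm, amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Tt}{\mathbb T}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CD}{\mathcal D}
\newcommand{\CR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
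\newcommand{\da}{\mathrm{da}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\sub}{\subseteq}
\newcommand{\cov}{\sqsubseteq}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}

\title{Fields interpretable in the differential field of transseries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the infinite fields interpretable in the differential field of transseries, and in any closed $H$-field. Up to definable isomorphism, they are the residue fields of the definable convex subrings and the algebraic closures of these. This settles, in corrected form, a conjecture of Aschenbrenner, Chernikov, Gehret and Ziegler.
\end{abstract}

\maketitle

In \cite{HHP}, Halevi, Hasson and Peterzil determined the fields interpretable in a $p$-adically closed field without describing its imaginaries. They find a one-dimensional quotient inside the field, rule out quotients of the wrong kind, and let the field act by Jacobians. We adapt this method to the differential field $\Tt$ of transseries.

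Aschenbrenner, Chernikov, Gehret and Ziegler showed that $\Tt$ interprets no infinite field of positive characteristic. They conjectured that the only infinite fields interpretable in $\Tt$ are $\Tt$, $\Rr$ and their algebraic closures \cite[Conjecture 7.4]{ACGZ}. This list is too short. The convex subring
\[
\{f\in\Tt: f\preceq x^n\text{ for some }n\}=\{f\in \Tt: f\preceq 1\text{ or }f'/f\preceq 1/x\}
\]
is definable. Its residue field is real closed and non-archimedean, and has an element whose powers are cofinal. So it is isomorphic to none of the four fields, even abstractly. We prove that residue fields are all that is missing.

\begin{introtheorem}\label{T:intro}
Let $K$ be a closed $H$-field, for example $\Tt$. Every infinite field interpretable in $K$ is definably isomorphic to $k_V$ or to $k_V(\sqrt{-1})$, where $k_V$ is the residue field of a uniquely determined definable convex subring $V$ of $K$.
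\end{introtheorem}

The largest such ring gives $K$ itself and the smallest gives the constant field.

Theorems of this type are known for fields definable in o-minimal fields \cite{OPP}, in $\Qq_p$ \cite{Pil} and in $1$-h-minimal fields \cite{AcHa}. For interpretable fields they are known in algebraically closed valued fields \cite{HrRid} and in several other dp-minimal valued fields \cite{HHP,HHP2}. In all these structures an infinite definable subset of the line has interior. In $\Tt$ the constants form an infinite discrete definable set, and the dp-rank is infinite, since each $\Rr^n$ embeds definably into $\Tt$.

We therefore replace finite sets by sets of differential dimension $0$, and dp-rank by the differential transcendence degree of residue fields. Sections 2 and 3 find, up to such sets, a quotient $\CO/\ep\CO$ of the valuation ring in every interpretable set that is not itself of this negligible kind. Section 4 compares these quotients inside a field, which singles out $V$. In Section 5 the field acts by Jacobians, an idea going back to \cite{OPP}; here they are matrices of differential operators. No elimination of imaginaries is used.

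\section{Background and preliminaries}

\subsection{Closed $H$-fields}
We use the terminology of \cite{ADH}. An $H$-field is \emph{closed} if it is Liouville closed, $\omega$-free and newtonian. We work in a monster model $K$ of the theory of such a field. Its constant field is $C$, the convex hull of $C$ is $\CO$, and $v$ is the valuation of $\CO$. The relations $\preceq,\prec,\asymp,\sim$ refer to $v$, and $f^\dagger=f'/f$. For $\rho,\sigma\succ1$ we write $\rho\ll\sigma$ if $\rho^n\prec\sigma$ for all $n$. Rational powers are taken of absolute values.

A \emph{model} is an elementary substructure of $K$, and $L$ always denotes a small differential subfield. Definable sets may use parameters and may live in $K^{\eq}$. The prefix d stands for ``differentially''.

Recall that $0\ne f\prec g$ implies $f^\dagger<g^\dagger$. If $f,g>C$ and $f'=g^\dagger$, we call $f$ a \emph{logarithm} of $g$, written $\log g$, and $g$ an \emph{exponential} of $f$; then $f\ll g$. In a model every element $>C$ has both, and taking exponentials preserves $\prec$.

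For $x>C$, the field $K$ with the derivation $f\mapsto f'/x'$ is again a closed $H$-field. This derivation is \emph{small}, that is, $f\prec1$ implies $f'\prec 1$, and it sends $x$ to $1$. We call this change \emph{passing to $x$}. Over differential subfields containing $x$ it affects neither definability nor d-algebraicity. We assume from the start that the derivation is small. After passing to $x$, all base fields are understood to contain $x$ and to be closed under the original derivation.

\begin{fact}\label{F:basic}
\begin{enumerate}
\item The theory of $\Tt$ is model complete, and its models are the closed $H$-fields with small derivation \cite[Chapter 16]{ADH}. These are exactly the Liouville closed $H$-fields with small derivation in which differential polynomials have the intermediate value property \cite{IVP}.
\item Every definable subset of $C^n$ is semialgebraic \cite[16.0.2]{ADH}.
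\item Every $L$-definable subset of $K^n$ is a boolean combination of sets $\{P=0\}$ and $\{Q\neq0,\ P/Q\in S\}$, where $P,Q\in L\{Y_1,\dots,Y_n\}$ and $S$ is one of $K^{>0}$, $\CO$, $\Lambda$, $\Omega$ \cite[16.0.1]{ADH}.
\end{enumerate}
\end{fact}

Here $\Lambda=\{-h^{\dagger\dagger}:h\succ1\}$ and $\Omega=\{f: 4h''+fh=0\text{ for some }h\ne0\}$. Let $\ell_n\in\Tt$ be the $n$-th iterated logarithm of $x$, and put $\gamma_n=1/(\ell_0\cdots\ell_n)$ and $\lambda_n=\gamma_0+\dots+\gamma_n$. Then $\Lambda(\Tt)$ and $\Omega(\Tt)$ are the downward closures of the sequences $(\lambda_n)$ and $(\gamma_0^2+\dots+\gamma_n^2)$; see \cite[Section 3]{Dim}. The following therefore hold in $\Tt$, and hence in $K$, whenever $x'=1$.
\begin{itemize}
\item[(Q1)] Each of the four sets $S$ is invariant under multiplication by $1+x^{-1}\CO$.
\item[(Q2)] If $f\prec x^{-2}$ or $f\succ1$, then whether $f\in S$ depends only on the sign of $f$ and on which alternative holds.
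\end{itemize}
By (Q1), tuples $a$ and $b$ agree on a formula as in Fact \ref{F:basic}(3) as soon as $P(b)\in P(a)(1+x^{-1}\CO)$ for each $P$ occurring in it.

Over a closed $H$-field every divergent pseudocauchy sequence is of d-transcendental type. Its pseudolimits generate immediate extensions, all isomorphic over the base \cite[Section 11.4 and 14.0.2]{ADH}. By compactness this gives:

\begin{fact}\label{F:imm}
Let $M$ be a small model and suppose that $v(z-M)$ has no largest element. For every nonzero $P\in M\{Y\}$ there are $a\in M$ and $r\in M^\times$ such that $z-a\prec r$ and $P(y)\sim P(a)\neq0$ whenever $y-a\prec r$. In particular $z$ is d-transcendental over $M$ and $M\la z\ra$ is an immediate extension of $M$.
\end{fact}

For a valuation written multiplicatively as $|\cdot|$, let $\|P\|$ be the largest value of a coefficient of $P$. We need the Equalizer Theorem \cite[6.0.1]{ADH}.

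\begin{fact}\label{F:eq}
In a valued differential field of equicharacteristic $0$ with small derivation and divisible value group, let $P(Y),Q(Y)$ be nonzero homogeneous differential polynomials of different degrees. Then $\|P(\ep Y)\|=\|Q(\ep Y)\|$ for some $\ep\ne0$.
\end{fact}

Call $u$ \emph{deep} over a model $M$ if $C<u<a$ for all $a\in M$ with $a>C$. An exponential of a deep element is deep.

\begin{lemma}\label{L:deep}
If $u$ is deep over a small model $M$, then $M\la u^{\dagger\dagger}\ra$ is an immediate extension of $M$, and $u$ is d-transcendental over $M$.
\end{lemma}
\begin{proof}
Let $a\in\Tt$. For large $n$ the monomial $\gamma_n$ does not occur in $a$, so $\lambda_n-a\succeq\gamma_n$. If $\Rr<h<\ell_{n+1}$, then $\lambda_n<-h^{\dagger\dagger}\in\Lambda$, so $-h^{\dagger\dagger}-a\sim\lambda_n-a$. Thus for every $a$ there are $r\ne0$ and $g>C$ such that $-h^{\dagger\dagger}-a\sim r$ whenever $C<h<g$. This statement transfers to $M$. Hence $v(-u^{\dagger\dagger}-M)$ has no largest element, and Fact \ref{F:imm} applies.
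\end{proof}

\subsection{Thin sets}
For $A\sub K$, let $A^{\da}$ consist of the elements d-algebraic over the differential field generated by $A$. It contains $C$, and is a model by Fact \ref{F:basic}(1).

\begin{definition}
A definable subset $Z$ of a sort $K^m/E$ is \emph{thin} if there is a nonzero $P\in K\{Y\}$ such that every element of $Z$ has a representative whose coordinates are zeros of $P$. For $B\sub K^{\eq}$, let $\cl(B)$ be the union of the thin $B$-definable sets. We write $Z\cov Z'$ if $Z\sub\cl(L\cup Z')$ for some $L$.
\end{definition}

A relation $R$ has \emph{thin fibres} if every $R_y=\{e:(y,e)\in R\}$ is thin. When $R$ is understood we put $D_e=\{y:(y,e)\in R\}$. Thinness of a member of a definable family is witnessed by a formula, stating that coefficients for $P$ exist. So $e\in\cl(By)$ if and only if $(y,e)$ lies in a $B$-definable relation with thin fibres.

\begin{lemma}
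For $A\sub K$, an $A$-definable set is thin if and only if it lies in $(A^{\da})^{\eq}$, and $\cl(A)=(A^{\da})^{\eq}$. Moreover $\cl$ is a closure operator of finite character, and $\cov$ is transitive.
\end{lemma}
\begin{proof}
A thin $A$-definable set has a witness $P$ over the model $A^{\da}$, and the zeros of $P$ lie in $A^{\da}$. The converse follows by compactness. For transitivity, consider a definable family of thin sets indexed by a thin set, all defined over $A\sub K$. Each index lies in $(A^{\da})^{\eq}$, hence so does each member. So the union is thin.
\end{proof}

\subsection{Coarsenings and generic points}
Let $V\supseteq\CO$ be a convex subring, not necessarily definable. We write $\fm_V$ for its maximal ideal and $k=k_V$ for its residue field, which is real closed. Its valuation is written multiplicatively as $|\cdot|$, and $k(L)=\res(V\cap L)$.

\begin{lemma}\label{L:est}
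Let $g\succ1$ and $n\geq1$.
\begin{enumerate}
\item If $g^{-1}\preceq f\preceq g$, then $f^{(j)}/f\prec g^{1/n}$ for all $j$. In particular $V$ and $\fm_V$ are closed under the derivation.
\item If $P\ne0$ is homogeneous of degree $d_i$ in $Y_i$, and $g^{-1}\preceq f_i\preceq g$ for all $i$, then
\[
|g|^{-1/n}\leq\frac{\|P(f_1Y_1,\dots,f_sY_s)\|}{\|P\|\prod_i|f_i|^{d_i}}\leq|g|^{1/n}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The $u$ with $u\prec g^{1/n}$ for all $n$ form a ring $A$. Smallness of the derivation, applied to $f^{\pm1/n}$, gives $f^\dagger\in A$. Applied to $u/g^{1/n}$, it shows that $A$ is closed under the derivation. This proves (1). The Leibniz rule now gives the upper bound in (2). The lower bound is the upper bound for the $f_i^{-1}$.
\end{proof}

So $k$ is a differential field. Call $V$ \emph{$x$-large} if $x'=1$ and $V$ contains some $g\gg x$. Every $V\ne\CO$ becomes $x$-large on passing to $x=\log g$, for any $g\in V$ with $g>C$. A tuple $t\in V^s$ is \emph{generic} over $L$ if $\res t$ is d-independent over $k(L)$. Equivalently, $|P(t)|=\|P\|$ for all $P$ over $L$.

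\begin{lemma}\label{L:gen}
Let $V$ be $x$-large and $x\in L$.
\begin{enumerate}
\item For every $s$, some $t\in(0,1)^s$ is generic over $L$.
\item For a differential field $L_1\supseteq L$, the d-transcendence degree of $k(L_1)/k(L)$ is at most that of $L_1/L$. So if $t\in V^s$ is generic over $L$ and $(La)^{\da}$ meets every $t_i+\fm_V$, then the tuple $a$ has length at least $s$.
\item If $t\in V^s$ is generic over $L$, then every $L$-definable set containing $t$ contains $t+\eta\CO^s$ for some $\eta$ with $|\eta|=1$.
\item The field $k(L^{\da})$ is d-algebraically closed in $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to treat $s=1$. Take $g\in V$ with $g\gg x$. Consider finitely many $P\in L\{Y\}$ whose largest coefficient is $\asymp1$, and reduce them modulo the maximal ideal of $\{f:f\preceq x^n\text{ for some }n\}$. A nonzero differential polynomial cannot vanish on $\Qq[x]$, so some $h\in\Qq[x]$ has $P(h)\succeq1/g$ for each of them. By saturation some $t\preceq g$ has $P(t)\succeq 1/g$ for all such $P$. This $t$ is generic, and one of $\pm t^{\pm1}$ lies in $(0,1)$.

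(2) Generic tuples are d-independent.

(3) For the finitely many nonzero $P$ in a defining formula, the coefficients of $P(t+Y)/P(t)$ are $\preceq g$ for some $g\in V$ with $g\succeq1$. Take $\eta=(xg)^{-2}$, and use Lemma \ref{L:est}(1) and (Q1).

(4) Suppose $\res t$ is d-algebraic over $k(L^{\da})$, and lift a minimal annihilator to $P$ over $V\cap L^{\da}$. If $P(t)=0$ we are done. Otherwise put $\ep=P(t)^{1/2}\in\fm_V$. The linear part $A$ of $P(t+Y)$ has $\|A\|=1$, by minimality. Let $E$ be generic over all these data. By Lemma \ref{L:est}(2), $|A(\ep E)|\geq|\ep|^{5/4}$, while the other terms of $P(t\pm\ep E)$ have value at most $|\ep|^{7/4}$. So $P(t+\ep E)$ and $P(t-\ep E)$ have opposite signs. Hence $P$ has a zero in $t+\fm_V$, and this zero lies in $L^{\da}$.
\end{proof}

\section{Definable subsets of $K$}

The goal of this section is Corollary \ref{C:split}, our substitute for weak o-minimality. We describe certain cuts by towers of logarithmic derivatives, as in \cite[Section 16.1]{ADH}. We do so for a coarser valuation, of the kind studied in \cite{PC}.

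A \emph{scale} is a sequence $x=x_0,x_1,\dots$ in which $x'=1$ and $x_{j+1}$ is an exponential of $x_j$. In this section $V=\{f:f\preceq x_j\text{ for some }j\}$ for a given scale. This ring is $x$-large. Comparing $f^\dagger$ with the $\pm x_j^\dagger$ gives, for $f\ne0$,
\begin{equation}\label{E:dagger}
|f|>1\iff f^\dagger>V,\qquad |f|<1\iff f^\dagger<V,\qquad |f|=1\iff f^\dagger\in V.
\end{equation}

\begin{definition}
Let $M$ be a model containing the scale. An element $y$ is \emph{regular} over $M$, of \emph{length} $n\leq\infty$, if there are $b_i\in M$ such that the elements
\[
z_0=y-b_0,\qquad z_{i+1}=z_i^\dagger-b_{i+1}
\]
satisfy $|z_i|\notin|M|$ for all $i<n$, and, if $n<\infty$, then $b_n=0$ and $|z_n-M|$ has no least element. We also regard the $z_i$ as $M$-definable partial functions of $y$.
\end{definition}

\begin{lemma}\label{L:cut}
Let $y$ be regular of length $n$ over a small model $M$, and let $p$ be the set of elements realizing the cut of $y$ in $M$.
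\begin{enumerate}
\item Every $y^*\in p$ is regular with the same $n$ and $b_i$, and $z_i(y^*)$ realizes the cut of $z_i(y)$. If an element $w$ of a model $N\supseteq M$ realizes the cut of $z_i(y)$, then $w\in z_i(p\cap N)$.
\item For every nonzero $P\in M\{Y\}$ there are $m\in M^\times$ and a monomial $\mu$ in the $z_i$, $i<n$, such that $P(y^*)\in m\mu(y^*)(1+\fm_V)$ for all $y^*\in p$.
\item The elements of $p$ are d-transcendental over $M$ and have the same type over $M$, and $k(M\la y\ra)=k(M)$. Every $M$-definable set containing $y$ contains an open interval around $y$ with endpoints in $M\cup\{\pm\infty\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose $|z|\notin|M|$. As $M$ contains the scale, the cut of $z$ determines, and is determined by, the sign of $z$ and the position of $|z|$ relative to $|M^\times|$. Every element of $M$ has the form $m^\dagger$. So by \eqref{E:dagger} for $z/m$, this position determines, and is determined by, the cut of $z^\dagger$. Also, if $|z-M|$ has no least element, then the cut of $z$ determines every $|z-a|$ with $a\in M$. Now use induction on $i$, and the Liouville closedness of $N$ for the last assertion.

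(2) For $0\le i<n$ and $a\in M$ we have $z_{i+1}-a=(z_i/m)^\dagger$ for some $m\in M$. Hence
\begin{equation}\label{E:large}
|z_{i+1}-a|>1.
\end{equation}
For $1\leq i<n$ it follows from Lemma \ref{L:est} that $|z_{i+1}|\leq|z_i^\dagger|<|z_i|$.

Consider $f=m\prod_{i<n}z_i^{k_i}$, with $m\in M^\times$ and integers $k_i$, almost all but not all zero. Let $j$ be least with $k_j\ne0$. Then $f^\dagger=a+\sum_ik_iz_{i+1}$ with $a\in M$. If $j+1<n$, then $|a+k_jz_{j+1}|\geq|z_{j+1}|$ exceeds the values of the remaining terms. If $j+1=n$, there are no remaining terms. In both cases $f^\dagger\notin V$, and $f^\dagger$ has the sign of $a+k_jz_{j+1}$. Thus:
\begin{equation}\label{E:mono}
\text{$|f|\ne1$, and whether $|f|>1$ is constant on $p$.}
\end{equation}

Using $z_i'=z_i(z_{i+1}+b_{i+1})$, write $P$ as a polynomial in the $z_i$, $i<n$. Its coefficients lie in $M$ if $n=\infty$, and are differential polynomials in $z_n$ over $M$ otherwise. By \eqref{E:mono} it remains to prove (2) for such a coefficient $Q\ne0$, evaluated on the cut of $z_n$.

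Fact \ref{F:imm} gives a ball $\{z:z-a\prec r\}$ containing $z_n$ on which $v(Q)$ is constant. We may choose its centre $a\in M$ with $|z_n-a|<|r|$. Evaluating at a generic element $\prec1$ shows that $\|Q(a+rY)\|=|Q(a)|$. So $Q(z)\in Q(a)(1+\fm_V)$ for all $z\in a+r\fm_V$, and this ball contains every realization of the cut of $z_n$.

(3) By (2), on $p$ a quotient of nonzero differential polynomials lies in $f(1+\fm_V)$, where either $f\in M^\times$ or $f$ is as in \eqref{E:mono}. Its membership in a set $S$ of Fact \ref{F:basic}(3) is constant on $p$, by (Q1) in the first case and by (Q2) in the second. If its value is $1$, we are in the first case, so $k(M\la y\ra)=k(M)$. The last assertion follows by compactness.
\end{proof}

Regular elements suffice to detect that a set is not thin.

\begin{lemma}\label{L:regular}
Let $R\sub K\times Z$ be definable with thin fibres, and suppose $\bigcup_yR_y$ is not thin. After passing to a suitable $x$, there are a small model $M$ containing a scale and any prescribed parameters for $R$, an element $y$ regular over $M$, and some $e\in R_y\setminus\cl(M)$.
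\end{lemma}
\begin{proof}
Take a small model $M_0$ containing the parameters, and $e\in R_y\setminus\cl(M_0)$. Let $N_0$ be a small model with $M_0y\sub N_0\sub(M_0y)^{\da}$. We first find a small model $M_1\supseteq M_0$ containing a scale such that, after moving $(y,e)$ over $M_0$,
\begin{equation}\label{E:inert}
e\notin\cl(M_1)\quad\text{and}\quad k((M_1y)^{\da})=k(M_1^{\da}).
\end{equation}

\smallskip\noindent\textbf{Case 1.} No element of $N_0$ is deep over $M_0$.

Choose $x$ deep over $M_0$ such that its type over $N_0e$ is finitely satisfiable in $M_0$. Then $x$ is deep over $N_0$, and finite satisfiability gives $e\notin\cl(M_0x)$. Put $\gamma=x^\dagger$ and $\lambda=\gamma^\dagger$, and then pass to $x$. Let $M_1\sub(M_0x)^{\da}$ be a small model containing $M_0$ and a scale starting at $x$.

All $x_j$ are deep over $N_0$, so $V\cap N_0=\CO\cap N_0$. By Lemma \ref{L:deep}, the field generated over $N_0$ by $\lambda$ and its original derivatives has $V$-residue field $C\cap N_0$. Adjoining $\gamma$ and $x$ to it gives $N_0\la x\ra$. So $k(N_0\la x\ra)$ has transcendence degree at most $2$ over a field of constants, and is therefore d-algebraic over $\Qq$. Lemma \ref{L:gen}(2),(4) give $k((N_0x)^{\da})\sub k(M_1^{\da})$, which proves \eqref{E:inert}.

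\smallskip\noindent\textbf{Case 2.} Some $u\in N_0$ is deep over $M_0$.

By Lemma \ref{L:deep} and exchange, $y\in(M_0u)^{\da}$, so $e\in\cl(M_0u)$. Pass to some $x$ deep over $M_0$, and let $M_1\supseteq M_0$ be a small model containing a scale starting at $x$. Move $(y,u,e)$ over $M_0$ so that its type over $M_1$ is finitely satisfiable in $M_0$. For a small model $N$ with $M_1\sub N\sub M_1^{\da}$, let $H_N$ be the convex subring of $N$ whose elements $>C$ are the ones deep over $M_0$. It contains the scale and is closed under exponentials in $N$.

Suppose that $w$ realizes the cut just above $H_N$. Then $|w|\notin|N|$. Let $f\in N$ with $f>C$, and write $f=g^\dagger$ with $g\in N$ and $g>C$. If $g\in H_N$, then $f\in H_N$, since $f\prec g$. If $f\in H_N$, then an exponential of $(xf)^2$ dominates $g$, so $g\in H_N$. Hence
\[
w^\dagger>f\iff w\succ g\iff g\in H_N\iff f\in H_N.
\]
So $w^\dagger$ realizes the same cut as $w$. By induction $w$ is regular over $N$, with all $b_i=0$.

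By finite satisfiability, $u$ realizes the cut just above $H_{M_1}$. By Lemma \ref{L:cut}(3), no element of $M_1^{\da}$ does. So $u$ realizes the cut just above $H_N$ for every $N$ as above. If $e\in N^{\eq}$ for one of them, then a formula witnessing $e\in\cl(M_0u)$ holds on an $N$-interval around $u$. This interval meets $M_0$, so $e\in\cl(M_0)$, a contradiction. Thus $e\notin\cl(M_1)$. Finally $k(M_1\la u\ra)=k(M_1)$, and \eqref{E:inert} follows from Lemma \ref{L:gen}(2),(4).

\smallskip
Now put $M^*=M_1^{\da}$, so that $y\notin M^*$. Start with $w=y$. If $|w-M^*|$ has no least element, stop. Otherwise let $b\in M^*$ minimize $|w-b|$. Then $|w-b|\notin|M^*|$, since otherwise \eqref{E:inert} would give a better approximation. Continue with $(w-b)^\dagger$, which lies in $M^*\la y\ra\setminus M^*$. This shows that $y$ is regular over $M^*$. By L\"owenheim--Skolem it is regular over a small model $M$ with $M_1\sub M\sub M^*$.
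\end{proof}

\begin{corollary}\label{C:split}
Let $D\sub K$ be $B$-definable, and let $\approx$ be a $B$-definable equivalence relation with convex classes on a subset of $K$. Then every class that meets both $D$ and its complement lies in $\cl(B)$.
\end{corollary}
\begin{proof}
Otherwise the set of such classes is not thin. Apply Lemma \ref{L:regular} to the map sending a point of such a class to its class. We get a model $M$ defining $D$ and $\approx$, and a regular $y$ whose class is of this kind and contains no point of $M$. By convexity, all points of the class realize the cut of $y$. So they have the same type over $M$, a contradiction.
\end{proof}

\section{Quotients of $\CO$ in an interpretable set}

For $\rho\succ1$ put $B_\rho=\CO/\rho^{-1}\CO$. The main result of this section finds some $B_\rho$ in every set that is not thin. It plays the role of the reduction to one-dimensional quotients in \cite{HHP}.

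\begin{proposition}\label{P:room}
Let $Z$ be definable and not thin. There are $L$ and $\rho\succ1$ such that for every $t\in\CO$ some $e\in Z$ satisfies
\[
e\in\cl(Lt)\quad\text{and}\quad t+\rho^{-1}\CO\in\cl(Le).
\]
\end{proposition}
\begin{proof}
Take an element of $Z$ outside the closure of the parameters. Add the coordinates of a representative to the parameters one at a time, stopping just before the element enters the closure. This gives a relation $R\sub K\times Z$ as in Lemma \ref{L:regular}. Let $M,y,e$ and the scale be given by that lemma, and let $p$ be as in Lemma \ref{L:cut}. Since $e\notin\cl(M)$, the set $D_e$ contains no point of $M$.

\smallskip\noindent\textbf{Case 1.} $y$ has finite length $n$.

As $e\in\cl(Mz_n)$, we may replace $y$ by $z_n$, change $R$ accordingly, and assume $n=0$. Besides $|\cdot|$ we use the valuation $|\cdot|_1$ of the $x$-large ring $V_1=\{f:f\preceq x_1^j\text{ for some }j\}$. Fix $E\asymp1$ that is generic over $M\la y\ra$ for $V_1$.

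Let $\theta(Y,U)$ say that $Y+U\CO\not\sub D_{e'}$ for some $e'\in R_Y$. Write $\theta$ as in Fact \ref{F:basic}(3), over $M$. For each $P(Y,U)$ that occurs, and each nonzero part $P_d$ of $P$ of degree $d$ in $U$, put
\[
A(U)=P_d(y,U),\qquad Q(U)=P_d(y+x_2U,U)-A(U).
\]
Then $A$ is nonzero and homogeneous of degree $d$, and all monomials of $Q$ have degree greater than $d$.

\begin{claim}
There are $a\in M$ and $\ep\in M^\times$ with $\ep\asymp y-a$ such that $\|Q(\ep U)\|_1<\|A(\ep U)\|_1$ for all these pairs $(A,Q)$.
\end{claim}
\begin{proof}
Let $J=\{\ep\in M:|\ep|<|y-a|\text{ for all }a\in M\}$. We first check the inequality for nonzero $\ep\in J$. In that case $y^*=y+x_2\ep E$ lies in $p$. Write $P_d(Y,\ep U)=\sum_\mu P_\mu(Y)\mu(U)$, with distinct monomials $\mu$ and $P_\mu\in M\{Y\}$. Lemma \ref{L:cut}(2) gives $P_\mu(y^*)\in P_\mu(y)(1+\fm_V)$, so
\[
\|Q(\ep U)\|_1=|Q(\ep E)|_1=\Big|\sum_\mu\big(P_\mu(y^*)-P_\mu(y)\big)\mu(E)\Big|_1<\max_\mu|P_\mu(y)|_1=\|A(\ep U)\|_1.
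\]
The value group of $M\la y\ra$ under $|\cdot|_1$ is that of $M$. By Fact \ref{F:eq}, for each nonzero homogeneous part $Q_j$ of $Q$ there is $\ep_j\in M^\times$ with $\|Q_j(\ep_jU)\|_1=\|A(\ep_jU)\|_1$. By what we have just shown, $\ep_j\notin J$. As $|y-M|$ has no least element, we can find $a\in M$ with $|y-a|<|\ep_j|$ for all of the finitely many $\ep_j$, and $\ep\in M$ with $\ep\asymp y-a$. Each $Q_j$ has larger degree than $A$, so Lemma \ref{L:est}(2) gives $\|Q_j(\ep U)\|_1<\|A(\ep U)\|_1$.
\end{proof}

Put $y_1=y+x_2\ep E$. By the claim and the genericity of $E$, every $P$ occurring in $\theta$ satisfies $P(y_1,\ep E)\in P(y,\ep E)(1+\fm_{V_1})$. Now $\theta(y,\ep E)$ holds, because $a\in y+\ep\CO$ and $a\notin D_e$. So $\theta(y_1,\ep)$ holds by (Q1).

By Lemma \ref{L:gen}(3), applied to $E$, there is $\eta$ with $|\eta|_1=1$ such that $\theta(y',\ep)$ holds for all $y'\in y_1+\rho\ep\CO$, where $\rho=x_2\eta\succ1$. Given $t\in\CO$, put $y'=y_1+\rho\ep t$ and let $e'\in R_{y'}$ witness $\theta(y',\ep)$. Corollary \ref{C:split} gives $y'+\ep\CO\in\cl(Me')$. So $e'$ is as required, with $L=M\la y_1,\rho\ra$.

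\smallskip\noindent\textbf{Case 2.} $y$ has infinite length.

If $f\prec g$ then $f^\dagger<g^\dagger$, and if $f\asymp g$ then $f^\dagger-g^\dagger\prec1$. By induction, using \eqref{E:large}, each $z_i$ is monotone on $p$ up to an error in $\CO$.

For $i\geq1$ and $j\geq0$, let $y_1\approx_{ij}y_2$ mean that $z_i$ is defined on the closed interval between $y_1$ and $y_2$, and is constant there modulo $x_j\CO$. This is an $M$-definable equivalence relation with convex classes. By \eqref{E:large}, the class of $y_1\in p$ contains no point of $M$. By monotonicity it equals
\[
\{y_2\in p:z_i(y_2)-z_i(y_1)\preceq x_j\}.
\]
By Lemma \ref{L:cut}(1) and \eqref{E:large}, $z_i(p)$ contains $z_i(y_1)+V$. In particular the class has points on both sides of $y_1$.

\begin{claim}
For some $i,j$, the $\approx_{ij}$-class of some point of $p\cap D_e$ is not contained in $D_e$.
\end{claim}
\begin{proof}
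Suppose not, and let $D\sub p$ be the convex component of $y$ in $D_e$. Then $D$ is a union of $\approx_{ij}$-classes for all $i,j$, and has no largest element. Take a small model $N\supseteq My$ with $e\in N^{\eq}$, and $u\in D$ greater than all of $D\cap N$.

Suppose $|z_i(u)|=|m|$ with $m\in N$. Then $w=m^\dagger-b_{i+1}\in N$ satisfies $z_{i+1}(u)-w\preceq x_j$ for some $j$. Lemma \ref{L:cut}(1) gives $y_\pm\in p\cap N$ with $z_{i+1}(y_\pm)=w\pm x_{j+1}$. These points lie in the $\approx_{i+1,j+1}$-class of $u$, hence in $D$, and they are on opposite sides of $u$. This contradicts the choice of $u$.

So $u$ is regular over $N$, and $D$ contains an interval $(\alpha,\beta)\ni u$ with $\beta\in N\cup\{\infty\}$. By the choice of $u$, $\beta\notin D$, so $\beta=\sup D$. If $\beta$ were in $p$, its $\approx_{10}$-class would meet $D$, forcing $\beta\in D$. Since $D$ misses $M$, it follows that $\beta\in M\cup\{\infty\}$. Symmetrically, $D$ has an infimum in $M\cup\{-\infty\}$. But then $D$ meets $M$.
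\end{proof}

Fix such $i,j$. All points of $p$ have the same type over $M$. So for every $y'\in p$ there is $e'\in R_{y'}$ such that the class of $y'$ is not contained in $D_{e'}$. By Corollary \ref{C:split} this class lies in $\cl(Me')$, and hence so does $z_i(y')+x_j\CO$. Given $t\in\CO$, apply this to some $y'\in p$ with $z_i(y')=z_i(y)+x_{j+1}t$. Note that $y'\in(Myt)^{\da}$. The proposition follows with $L=M\la y\ra$ and $\rho=x_{j+1}/x_j$.
\end{proof}

The next two lemmas come from counting generic residues.

\begin{lemma}\label{L:sizes}
If $1\prec\rho\ll\sigma$, then $B_\sigma\not\cov B_\rho$. In particular no $B_\sigma$ is thin.
\end{lemma}
\begin{proof}
We may assume $\rho>0$. Let $V=\{f:f\preceq\rho^n\text{ for some }n\}$ and pass to $x=\log\rho$. Suppose $B_\sigma\sub\cl(L\cup B_\rho)$, where $x,\rho,\sigma\in L$. Take $t\in\CO$ generic over $L$. Then $t+\sigma^{-1}\CO\in\cl(Lu_1\dots u_s)$ for some $u_i=a_i+\rho^{-1}\CO$. Let $E\in\CO^s$ be generic over $L\la t,a_1,\dots,a_s\ra$, and put $t_i=a_i+\rho^{-1}E_i\in u_i$. The tuple $(t,t_1,\dots,t_s)$ is generic over $L$. Yet $(Lt_1\dots t_s)^{\da}$ meets $t+\sigma^{-1}\CO\sub t+\fm_V$, contradicting Lemma \ref{L:gen}(2).
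\end{proof}

\begin{lemma}\label{L:rank}
Let $Z$ be definable and not thin. For every $L$ and $s\ge1$ there are $e_1,\dots,e_s\in Z$ that do not all lie in $\cl(La)$ for any $a\in K^{s-1}$.
\end{lemma}
\begin{proof}
Enlarge $L$ so that Proposition \ref{P:room} holds for $L$ and some $\rho>C$. Choose a convex subring $V\supsetneq\CO$ with $\rho\notin V$, and make it $x$-large with $x\in L$. Take $t\in\CO^s$ generic over $L$, and $e_i\in Z$ with $t_i+\rho^{-1}\CO\in\cl(Le_i)$. Now apply Lemma \ref{L:gen}(2).
\end{proof}

From now on $\CF$ is an infinite field interpretable in $K$. The following maximality argument is familiar from the study of fields of finite rank.

\begin{corollary}\label{C:hom}
Let $Y\sub\CF$ be type-definable over a small set $B$ defining $\CF$, with $Y\not\sub\cl(B)$. There are $c_1,\dots,c_s\in\CF$ such that every $c\in\CF$ satisfies
\begin{equation}\label{E:hom}
c(y-y')=\sum_{i=1}^sc_i(y_i-y_i')\quad\text{for some }y,y',y_i,y_i'\in Y\text{ with }y\ne y'.
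\end{equation}
In particular, $\CF\cov Y$ for every definable $Y\sub\CF$ that is not thin.
\end{corollary}
\begin{proof}
Let $\CF$ be a quotient of a subset of $K^m$. Suppose that $(y_i)\mapsto\sum c_iy_i$ is injective on $Y^s$. By compactness it is injective on $Y_1^s$ for some $B$-definable $Y_1\supseteq Y$. Any $s$ elements of $Y_1$ are then definable from $B$, the $c_i$ and one tuple in $K^m$. As $Y_1$ is not thin, Lemma \ref{L:rank} gives $s\leq m$. Take $s$ maximal. Adding any $c$ to the list destroys injectivity, and this gives \eqref{E:hom}.
\end{proof}

\section{The residue field attached to $\CF$}

In this section and the first part of the next, $\CF$ is not thin. By Corollary \ref{C:hom}, every non-thin part of $\CF$ is as large as $\CF$ in the sense of $\cov$. We show that this forces $\CF$ to have the size of a residue field. First we need to know that radii are stable under small movements of a generic point.

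\begin{lemma}\label{L:perturb}
Let $V$ be $x$-large and let $t\in V$ be generic over $L$. Let $\ep_1,\ep_2\in\fm_V$ be nonzero with $\ep_2^2\preceq\ep_1\preceq\ep_2$, and let $\eta\preceq\ep_2^{1/2}$. Then $(t,v\ep_1,v\ep_2)$ and $(t+\eta,v\ep_1,v\ep_2)$ have the same type over $L$.
\end{lemma}
\begin{proof}
Take $E_1,E_2\asymp1$ jointly generic over $L\la t,\ep_1,\ep_2\ra$, and abbreviate $\ep E=(\ep_1E_1,\ep_2E_2)$. By (Q1) it suffices to show that $P(t+\eta,\ep E)\in P(t,\ep E)(1+\fm_V)$ for every $P\in L\{Y,U_1,U_2\}$. Since $|P(t,\ep E)|=\|P(t,\ep U)\|$, we may assume that $P\ne0$ is homogeneous in $U_1$ and in $U_2$.

Put $G(U)=P(t+\eta,U)-P(t,U)$. All derivatives of $\eta$ are $\preceq\ep_2^{1/3}$, and $t$ is generic. Comparing coefficients gives $\|G\|\leq|\ep_2|^{1/3}\|P(t,U)\|$. Applying Lemma \ref{L:est}(2) to $G$ and to $P(t,U)$, we obtain
\[
|G(\ep E)|\leq\|G(\ep U)\|\leq|\ep_2|^{1/9}\|P(t,\ep U)\|<|P(t,\ep E)|.\qedhere
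\]
\end{proof}

\begin{proposition}\label{P:V}
There is a definable convex subring $V\supsetneq\CO$ such that $\CF\cov k_V$, while $\CF\not\cov B_\sigma$ for every $\sigma\in V$ with $\sigma\succ1$.
\end{proposition}
\begin{proof}
By Proposition \ref{P:room} and compactness, there are $L$, $\rho\in L$ with $\rho>C$, and an $L$-definable $R\sub\CO\times\CF$ with thin nonempty fibres, such that $t+\rho^{-1}\CO\in\cl(Le)$ for all $(t,e)\in R$. For $(t,e)\in R$ put
\[
I(t,e)=\{\ep:t+\ep\CO\sub D_e\}.
\]
This is a definable convex subgroup of $K$. It lies in $\rho^{-1}\CO$, because $D_e$ meets only a thin set of cosets of $\rho^{-1}\CO$, whereas no $B_\sigma$ is thin. Fix a convex subring $V_0\supsetneq\CO$ with $\rho\notin V_0$, and make it $x$-large with $x\in L$. In this proof, ``generic'' refers to $V_0$.

\begin{claim}
Let $t\in\CO$ be generic over $L$ and $e\in R_t$. Then $I(t,e)=\fm_V$ for a definable convex subring $V\supsetneq\CO$, and $\CF\not\cov B_\sigma$ for all $\sigma\in V$ with $\sigma\succ1$.
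\end{claim}
\begin{proof}
Write $I=I(t,e)$, and let $\ep_2\notin I$ with $\ep_2\preceq\rho^{-1/2}$. By Lemma \ref{L:perturb}, for every $t'\in t+\ep_2^{1/2}\CO$ there is $e'\in R_{t'}$ with $\ep_2\notin I(t',e')$. Corollary \ref{C:split} gives $t'+\ep_2\CO\in\cl(L\ep_2e')$. Therefore
\begin{equation}\label{E:lower}
B_{\ep_2^{-1/2}}\cov\CF.
\end{equation}

Suppose that some nonzero $\ep_1\in I$ satisfies $\sigma:=\ep_2/\ep_1\ll\ep_2^{-1}$. Let $Y$ be the set of all $e'$ for which there is $t'\in t+\sigma\ep_2\CO$ with
\[
e'\in R_{t'},\qquad\ep_1\in I(t',e'),\qquad\ep_2\notin I(t',e').
\]
By Lemma \ref{L:perturb}, every $t'$ in this ball occurs. As above we get $B_\sigma\cov Y$, so $Y$ is not thin. On the other hand, such an $e'$ lies in the thin set $\bigcap\{R_{t''}:t''\in t'+\ep_1\CO\}$, which is definable over $L$ and the coset $t'+\ep_1\CO$. So $Y\cov B_{\sigma^2}$. Now \eqref{E:lower} and Corollary \ref{C:hom} give
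\[
B_{\ep_2^{-1/2}}\cov\CF\cov Y\cov B_{\sigma^2},
\]
contradicting Lemma \ref{L:sizes}.

So there is no such pair $\ep_1,\ep_2$. By saturation there is $n$ such that $\ep^{1+1/n}\notin I$ whenever $\ep\notin I$ and $\ep\preceq\rho^{-1/2}$. Iterating, the complement of $I$ is closed under squaring. Hence $V=\{0\}\cup\{f\ne0:1/f\notin I\}$ is a definable convex subring with maximal ideal $I$, and it contains $\rho^{1/2}$.

Let $\sigma\in V$ with $\sigma\succ1$. By saturation, $V$ contains some $\tau\gg\sigma$ with $\tau\succeq\rho$. Then $B_\tau\cov\CF$ by \eqref{E:lower} with $\ep_2=\tau^{-2}$. So $\CF\not\cov B_\sigma$ by Lemma \ref{L:sizes}.
\end{proof}

Take $(t_1,t_2,t_3)\in\CO^3$ generic over $L$ and $e_i\in R_{t_i}$. Let $V_i$ be the rings given by the claim, numbered so that $V_1\sub V_2\sub V_3$. By Lemma \ref{L:gen}(2), no two of the $e_i$ lie in $\cl(La)$ for a single $a\in K$.

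Suppose $\sigma\in V_3\setminus V_2$. The set of $e$ such that $D_e$ contains a coset of $\sigma^{-1}\CO$ is $L\sigma$-definable and contains $e_1$ and $e_2$. So it is not thin, and it is $\cov B_\sigma$ as before. Then $\CF\cov B_\sigma$, contradicting the claim for $V_3$. Thus $V_2=V_3=:V$.

Finally, let $Y$ be the set of $e$ such that $D_e$ contains a coset of $\fm_V$. Then $Y\cov k_V$. Also $Y$ is definable over $Lt_3e_3\sub\cl(Lt_3)$, and contains $e_2\notin\cl(Lt_3)$. So $Y$ is not thin, and $\CF\cov Y\cov k_V$.
\end{proof}

Fix this $V$, put $k=k_V$, and make $V$ $x$-large. Fix a small model $M_0\ni x$ over which $\CF$ and $V$ are defined, with $\CF\sub\cl(M_0\cup k)$. Let $M\supseteq M_0$ be any small model.

\begin{lemma}\label{L:k}
\begin{enumerate}
\item For $\zeta\in k$ and a tuple $\xi$ from $k$, we have $\zeta\in\cl(M\xi)$ if and only if $\zeta$ is d-algebraic over $k(M)\la\xi\ra$.
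\item A Kolchin dense definable subset of $k^s$ has nonempty interior. A definable subset of $k$ that is not thin is Kolchin dense.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{L:gen}(4), the zero set in $k$ of a nonzero differential polynomial is thin. This gives one direction of (1) and the last assertion of (2). For the other direction of (1) we may therefore assume that $\xi$ is d-independent over $k(M)$. Lift it to a tuple $t$. If $\zeta\in\cl(M\xi)$, then $\zeta\in k((Mt)^{\da})$, and Lemma \ref{L:gen}(2) applies. A Kolchin dense definable set contains, by saturation, the residue of a tuple generic over its parameters. So it has interior by Lemma \ref{L:gen}(3).
\end{proof}

For a finite tuple $e$ from $\CF$, put $k_e=k\cap\cl(Me)$. This is a differential field. By Lemma \ref{L:gen}(2), its d-transcendence degree over $k(M)$ is at most the length of a representative of $e$. The next proposition says that $k_e$ provides coordinates for $e$.

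\begin{proposition}\label{P:coord}
Every $e\in\CF$ lies in $\cl(M\cup k_e)$.
\end{proposition}
\begin{proof}
Let $\xi$ be a d-transcendence basis of $k_e$ over $k(M)$. Choose $\zeta\in k^s$ with $e\in\cl(M\xi\zeta)$ and $s$ minimal, and suppose $s\geq1$. By minimality and Lemma \ref{L:k}(1), $\zeta$ is d-independent over $k_e$.

We check that $\zeta_s\notin\cl(Me\zeta_{<s})$. Otherwise $\zeta$ lies in an $Me$-definable $X\sub k^s$ with thin fibres over $k^{s-1}$. By Lemma \ref{L:k}, $X$ is not Kolchin dense. The differential polynomials over $k$ that vanish on $X$, of order and degree below a large bound, form a nonzero $Me$-definable vector space. Its reduced echelon basis has coefficients in $k\cap\dcl(Me)\sub k_e$. This contradicts the d-independence of $\zeta$.

Put $B=M\xi\zeta_{<s}$, and take a $B$-definable $R\sub k\times\CF$ with thin fibres and $e\in R_{\zeta_s}$. The set $D_e$ contains $\zeta_s\notin\cl(Be)$, so it is not thin and has interior. Let $Z$ be the set of $e'$ such that $D_{e'}$ has interior. It is $B$-definable and contains $e\notin\cl(B)$, so it is not thin.

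For $\sigma\in V$ with $\sigma\succ1$, let $Z_\sigma$ be the set of $e'$ such that $D_{e'}\supseteq\res(a+\sigma^{-1}\CO)$ for some $a\preceq\sigma$. Then $Z$ is the directed union of the $Z_\sigma$, and $Z_\sigma$ is $B\sigma$-definable. By Lemma \ref{L:rank} with $s=2$, some $Z_\sigma$ is not thin. But then $\CF\cov Z_\sigma\cov B_{\sigma^2}$, contradicting Proposition \ref{P:V}.
\end{proof}

\section{Embedding the field $\CF$ into $k(\sqrt{-1})$}

We keep the notation of the previous section, and take $M$ to be $|M_0|^+$-saturated and strongly $|M_0|^+$-homogeneous. Write $i=\sqrt{-1}$. We first represent $\CF(M)$ by matrices of differential operators. We then pass to leading coefficients and to an eigenvalue.

Let $\CD$ be the skew field of fractions of $k[\partial]$. The K\"ahler differentials $\Omega_{k/k(M)}$ form a $k[\partial]$-module, with $\partial(d\xi)=d(\xi')$. Elements of $k$ are d-independent over $k(M)$ exactly when their differentials are $\CD$-linearly independent in $\CD\otimes_{k[\partial]}\Omega_{k/k(M)}$; see \cite{JJ} or \cite[Section 5.9]{ADH}. For a tuple $e$ from $\CF$, let $T(e)$ be the $\CD$-span of $dk_e$. Lemma \ref{L:k}(1) and Proposition \ref{P:coord} give
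\begin{equation}\label{E:T}
T(e,e')=T(e)+T(e'),\qquad\text{and}\qquad T(e')\sub T(e)\ \text{ if }e'\in\cl(Me).
\end{equation}

Let $n$ be the maximum of $\dim T(e)$ for $e\in\CF$. It is finite, and it is positive because $\CF\not\sub\cl(M)$. Call $a_1,\dots,a_s\in\CF$ \emph{independent} if the spaces $T(a_j)$ have dimension $n$ and their sum is direct.

We shall need to extend independent tuples. Take $e$ with $\dim T(e)=n$ and a d-transcendence basis $\xi$ of $k_e$. Then $\cl(Me)=\cl(M\xi)$. A formula over $M$ witnessing that such an $e$ exists holds on a neighbourhood of $\xi$, by Lemma \ref{L:gen}(3). This neighbourhood contains tuples that are d-independent over any given small subfield of $k$. So for any finite tuple $b$ from $\CF$ there is $a\in\CF$ with $\dim T(a)=n$ and $T(a)\cap T(b)=0$.

The next proof follows the classical coordinatization of projective geometry.

\begin{lemma}\label{L:rep}
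Each independent pair $(a_1,a_2)$ canonically determines a ring homomorphism $\phi:\CF(M)\to\operatorname{End}_{\CD}T(a_1)$. Different pairs give isomorphic representations.
\end{lemma}
\begin{proof}
Extend the pair to an independent triple, and put $T_j=T(a_j)$. Let $c,c',c''\in\CF(M)$ and $j<l$. By \eqref{E:T}, $T(a_j+ca_l)+T_l=T_j\oplus T_l$. As $\dim T(a_j+ca_l)\leq n$, this space is the graph of a linear map $\theta_{jl}(c):T_j\to T_l$. We have $\theta_{jl}(0)=0$, and by symmetry $\theta_{jl}(c)$ is invertible for $c\ne0$.

In the same way, $T(a_1+ca_2+c'a_3)$ is a graph over $T_1$. It lies in both $T(a_1+ca_2)+T_3$ and $T(a_1+c'a_3)+T_2$, so it is the graph of $(\theta_{12}(c),\theta_{13}(c'))$. The identity
\[
a_1+ca_2+(c'+cc'')a_3=(a_1+c'a_3)+c(a_2+c''a_3)
\]
and \eqref{E:T} now give
\[
\theta_{13}(c'+cc'')=\theta_{13}(c')+\theta_{23}(c'')\theta_{12}(c).
\]
Taking $c'=0$ yields $\theta_{13}(cc'')=\theta_{23}(c'')\theta_{12}(c)$, and it follows that $\theta_{13}$ is additive. Put $\phi_{jl}(c)=\theta_{jl}(1)^{-1}\theta_{jl}(c)$. Setting $c''=1$, and separately $c=1$, we get
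\[
\phi_{12}=\phi_{13}=\theta_{12}(1)^{-1}\phi_{23}\,\theta_{12}(1).
\]
Also $\theta_{13}(cc'')=\theta_{13}(c'')\phi_{12}(c)$. So $\phi=\phi_{12}$ is a ring homomorphism, and the pairs $(a_1,a_2)$ and $(a_2,a_3)$ give isomorphic representations. Any two pairs can be compared in two such steps each with a third pair that is independent of both.
\end{proof}

In particular $\CF$ has characteristic $0$. Order and leading coefficient define a homomorphism $\CD^\times\to\Zz\times k^\times$. Compose it with the Dieudonn\'e determinant \cite{Die}, as in \cite{SK}, and with $\phi$. This gives a homomorphism
\[
(\delta,N):\CF(M)^\times\to\Zz\times k^\times,
\]
which does not depend on the pair $(a_1,a_2)$. So $N$ commutes with the automorphisms of $K$ over $M_0$ that preserve $M$. In particular its values lie in $k(M)$.

The map $\delta$ is trivial. Indeed, given $c$, saturation provides $d\in\CF(M)^\times$ such that, for all $j$, $d$ is a $3^j$-th power and $d/c$ is a $2^j$-th power; suitable powers of $c$ satisfy any finitely many of these conditions. Then $\delta(d)=\delta(d/c)=0$.

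\begin{lemma}\label{L:chi}
For each $c\in\CF(M)$ there is a monic polynomial $f_c$ of degree $n$ over $k(M)$ with $f_c(q)=N(q-c)$ for all $q\in\Qq\setminus\{c\}$. The set of field embeddings $\chi:\CF(M)\to k(M)(i)$ such that $f_c(\chi(c))=0$ for all $c$ is finite and nonempty.
\end{lemma}
\begin{proof}
Let $\CR\sub\CD$ be the valuation ring of elements of order at most $0$. Its residue field is $k$. Fix $c$ and a nonzero $u\in T(a_1)$, and take the shortest relation
\[
\phi(c)^mu+\sum_{j<m}d_j\phi(c)^ju=0,\qquad d_j\in\CD.
\]
On the cyclic subspace generated by $u$, the determinant of $q-\phi(c)$ is $\pm(q^m+\sum d_jq^j)$. For all but finitely many $q\in\Qq$, its order is $\max(0,\ord d_0,\dots,\ord d_{m-1})$. Extend this subspace to an invariant filtration of $T(a_1)$ with cyclic quotients. For almost all $q$, each quotient contributes a nonnegative order, and the total is $\delta(q-c)=0$. So all $d_j$ lie in $\CR$, and $\sum_j\CR\phi(c)^ju$ is finitely generated.

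Let $A$ be a finitely generated subring of $\CF(M)$. Apply the above to its commuting generators in turn, starting from a basis of $T(a_1)$. We obtain an $A$-invariant free $\CR$-submodule of rank $n$. Reduction modulo the maximal ideal of $\CR$ gives an action of $A$ on $k^n$.

A matrix over $\CR$ can be triangularized by row operations over $\CR$. So if its determinant has order $0$, the leading coefficient of that determinant is the ordinary determinant of the reduced matrix. Hence the characteristic polynomial of $c\in A$ on $k^n$ takes the value $N(q-c)$ at each rational $q\ne c$. It therefore does not depend on $A$ and has coefficients in $k(M)$. This is $f_c$.

A common eigenvector over $k(i)$ gives a ring homomorphism on $A$ sending each $c$ to a root of $f_c$. These roots lie in the algebraically closed field $k(M)(i)$. Compactness of the product of the finite root sets gives $\chi$ on all of $\CF(M)$.

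A $\Qq$-vector space is not a finite union of proper subspaces. So finitely many distinct embeddings take pairwise distinct values at some single point $c$. As $f_c$ has degree $n$, there are at most $n$ embeddings $\chi$.
\end{proof}

\begin{proposition}\label{P:nonthin}
If $\CF$ is not thin, then it is definably isomorphic to $k$ or to $k(i)$.
\end{proposition}
\begin{proof}
Automorphisms of $M$ over $M_0$ permute the embeddings of Lemma \ref{L:chi} by conjugation. Choose one embedding $\chi$, and $c_0$ at which they all differ. Then $\chi$ commutes with the automorphisms of $M$ over $B=M_0\cup\{c_0,\chi(c_0)\}$.

Take $e\in\CF(M)\setminus\cl(B)$, and let $Y$ be the set of realizations of its type over $B$. We have $\chi(e)\in\dcl(Be)$, so $\chi$ agrees on $Y(M)$ with a $B$-definable function $f$. Take $c_1,\dots,c_s$ as in Corollary \ref{C:hom}; by saturation we may choose them in $\CF(M)$. Then $\chi(c)=\zeta$ if and only if there are $y,y',y_j,y_j'\in Y(M)$ satisfying \eqref{E:hom} and
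\[
\zeta\,\big(f(y)-f(y')\big)=\sum_j\chi(c_j)\big(f(y_j)-f(y_j')\big).
\]
So $\chi$ is a function on a definable set whose graph is type-definable over a set of size $|M_0|$. By compactness it is definable. The same formula defines an embedding of $\CF$ into $k(i)$. Its image $F$ is not thin.

If $F\sub k$, then $F$ has interior by Lemma \ref{L:k}(2). Being a subfield, it equals $k$. Suppose instead that $c\in F\setminus k$. By the same reasoning it suffices to show that $F$ is Kolchin dense in $k(i)=k^2$.

Suppose it is not. The jets of elements of $F$ of a given order form a $\Qq$-vector space, whose Zariski closure is a linear subspace. So there are $A_1,A_2\in k(i)[\partial]$, not both zero, with
\[
A_1(y)+A_2(\bar y)=0\quad\text{for all }y\in F,
\]
where the bar denotes conjugation. Since $cF=F$, the pair $(A_1c-cA_1,\ A_2\bar c-cA_2)$ has the same property. If both operators are nonzero, this step lowers the order of the first and keeps the order of the second, as $\bar c\neq c$. So we may assume that exactly one of them is nonzero. Then the real and imaginary parts of all elements of $F$ are d-algebraic over a fixed small subfield of $k$. Thus $F$ is thin, a contradiction.
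\end{proof}

It remains to treat thin fields. Following \cite{HHM}, a definable set $S$ is \emph{co-analyzable in $0$ steps} if it is finite. It is \emph{co-analyzable in $r+1$ steps} if it is the union of a definable family $(S_c)_{c\in C}$ of sets co-analyzable in $r$ steps. This property passes to definable subsets and images. By \cite[Section 6]{Dim}, every definable subset of $K^m$ of differential dimension $0$ is co-analyzable in finitely many steps. Hence so is every thin set.

\begin{proposition}\label{P:thin}
If $\CF$ is thin, then it is definably isomorphic to $C$ or to $C(i)$.
\end{proposition}
\begin{proof}
Choose an infinite definable subset of $\CF$ that is co-analyzable in as few steps as possible. It is the union of a family $(S_c)_{c\in C}$ of finite sets, which have bounded size by saturation. As in \cite{HHP}, we code the sets $S_c$ by their elementary symmetric functions in $\CF$. One of the resulting maps $C\to\CF$ has infinite image $Y$. By Fact \ref{F:basic}(2), $Y$ is in definable bijection with a subset of $C$.

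Let $\CF$ be co-analyzable in $r$ steps. By Fact \ref{F:basic}(2) and induction, a definable subset of $C^s$ that is co-analyzable in $r$ steps has semialgebraic dimension at most $r$. So $Y^s$ does not inject definably into $\CF$ for $s>r$. The maximality argument of Corollary \ref{C:hom} now gives \eqref{E:hom}. Hence $\CF$ is the image of a definable subset of a power of $C$.

By Fact \ref{F:basic}(2) and elimination of imaginaries in real closed fields, $\CF$ is definably isomorphic to a field definable in the real closed field $C$. By \cite[Theorem 1.1]{OPP}, such an infinite field is definably isomorphic to $C$ or $C(i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:intro}]
The existence of a definable convex subring and a definable isomorphism descends from an elementary extension. So we may work in the monster model, with a small derivation. Since $k_{\CO}\cong C$, existence follows from Propositions \ref{P:nonthin} and \ref{P:thin}.

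For uniqueness, note that a definable convex subring contains $C$, by Fact \ref{F:basic}(2), and hence contains $\CO$. Let $V_1\subsetneq V_2$ be two such rings. Choose $\sigma\in V_2\setminus V_1$ and, by saturation, $\tau\in V_2$ with $\tau\gg\sigma$. Then $k_{V_1}\cov B_{\sigma^2}$ and $B_\tau\cov k_{V_2}$. So $k_{V_2}\not\cov k_{V_1}$ by Lemma \ref{L:sizes}. Thus neither $k_{V_2}$ nor $k_{V_2}(i)$ is definably isomorphic to $k_{V_1}$ or $k_{V_1}(i)$.
\end{proof}

\begin{corollary}
Every infinite field interpretable in $\Tt$ is real closed or algebraically closed. There are exactly $2^{\aleph_0}$ such fields up to definable isomorphism.
\end{corollary}
\begin{proof}
The first assertion holds because each $k_V$ is real closed. For $g>\Rr$, the ring $\{f:f\preceq g^n\text{ for some }n\}$ is defined in $\Tt$ by the formula $f\preceq1\vee f^\dagger\preceq g^\dagger$. The elements $g=\exp(x^r)$, for real $r>0$, give pairwise distinct rings. By the uniqueness in Theorem \ref{T:intro}, their residue fields are pairwise not definably isomorphic. The upper bound holds because $\Tt$ has cardinality $2^{\aleph_0}$.
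\end{proof}

\end{document}
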